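\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}

\begin{document}

\title[Nodal counts for generic potentials]{On the number of nodal domains\\ for generic Schr\"odinger operators on flat tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to logarithms, how fast the number of nodal domains grows for a Schr\"odinger operator with a generic analytic potential on a flat torus of dimension $d\geq2$. Every $k$-th eigenfunction has at most $k^{1/d}(\log k)^C$ nodal domains, and the exponent $1/d$ is optimal. The theorems of Courant and Pleijel give a bound linear in $k$, and this order is attained on the cubic torus without potential.

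The first part of the paper shows that each eigenfunction oscillates essentially in one direction. The second part turns this into a nodal count by means of the Faber--Krahn inequality. It also identifies the limiting distribution of the count: the proportion of eigenfunctions with exactly $2m$ nodal domains is $m^{-d}/\zeta(d)$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Short summary}~\\
Let $\nu(u)$ be the number of nodal domains of a real function $u$, that is, of connected components of $\{u\neq0\}$. Courant's theorem \cite{CH} says that $\nu(u_k)\leq k$ for the $k$-th eigenfunction of a Schr\"odinger operator. The true size of $\nu(u_k)$ is understood mainly when variables separate, or when $u_k$ is drawn at random from a large eigenspace. For the eigenfunctions of a typical operator, even the order of magnitude is in general unknown.

We solve this problem for typical analytic potentials on flat tori. The solution has two steps. We first locate the Fourier coefficients of \emph{every} high eigenfunction. We then count nodal domains, using a Faber--Krahn inequality to make sure that none of them is hidden in the error terms.

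\subsection{The Schr\"odinger operator}~\\
Let $\T$ be a flat torus of dimension $d\geq2$, with its measure normalized to one. Its characters are $e^{i\xi\cdot x}$, where $\xi$ runs through a lattice $\Lambda\subset\R^d$. We fix a set $\Lambda_+$ containing one point of each pair $\pm q$ in $\Lambda\setminus\{0\}$, and consider
$$
H=-\Delta+V\qquad\text{in } L^2(\T).
$$

\begin{assumption}\label{ass}
The numbers $\sigma,\kappa>0$ are fixed, $V_0$ is a fixed real function with $\sup_q e^{\sigma|q|}|\widehat V_0(q)|<\infty$, and
$$
V(x)=V_0(x)+\kappa\sum_{q\in\Lambda_+}e^{-\sigma|q|}\big(g_q\cos(q\cdot x)+h_q\sin(q\cdot x)\big),
$$
where the $g_q,h_q$ are independent and uniformly distributed in $[-1,1]$.
\end{assumption}

Any real-analytic $V_0$ is allowed, and $\kappa$ may be arbitrarily small. A property that holds almost surely in this setting is therefore shared by a dense set of smooth potentials.

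\subsection{Upper bounds}~\\
Pleijel \cite{Pl} combined Weyl's law with the Faber--Krahn inequality to show that $\limsup\nu(u_k)/k<1$ for planar domains. This was extended to closed manifolds by B\'erard and Meyer \cite{BM}, and to a large class of Schr\"odinger operators by Charron and L\'ena \cite{CL}. The constant was lowered by Bourgain \cite{Bo3} and Steinerberger \cite{St}.

All these bounds are linear in $k$, and no better order is valid for every potential. On the cubic torus, $\prod_j\sin(nx_j)$ has $(2n)^d$ nodal domains and an index comparable to $n^d$. Products of Sturm--Liouville eigenfunctions give the same order for any potential of the form $\sum_jV_j(x_j)$.

\subsection{Lower bounds and statistics}~\\
By the examples of Stern (see \cite{BH}), $\nu(u_k)$ need not tend to infinity. Hoffmann-Ostenhof \cite{HO} asked whether it is always unbounded along some sequence of eigenfunctions. Positive results are known on special surfaces \cite{GRS,JZ1}, while on certain circle bundles most eigenfunctions have two nodal domains \cite{JZ2}.

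Blum, Gnutzmann and Smilansky \cite{BGS} proposed to study the distribution of the nodal counts. For chaotic systems, Bogomolny and Schmit \cite{BS} predicted that $\nu(u_k)/k$ has a positive limit. Nazarov and Sodin \cite{NS} proved a law of this kind for random spherical harmonics. Bourgain \cite{Bo2} and Buckley and Wigman \cite{BW} obtained it for many deterministic eigenfunctions on the square torus.

Thus linear growth occurs on the square torus both for product eigenfunctions and for eigenfunctions resembling random waves. This raises the question whether any of it survives a typical perturbation.

\subsection{The nodal count for a generic potential}~\\
It does not. Almost surely, every orthonormal basis $(u_k)$ of real eigenfunctions of $H$, ordered by eigenvalue, satisfies
\begin{equation}\label{eq:intro1}
\nu(u_k)\leq k^{1/d}(\log k)^C\quad\text{for all large }k,
\qquad
\limsup_{k\to\infty}\frac{\log\nu(u_k)}{\log k}=\frac1d\,;
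\end{equation}
see Theorem \ref{thm:main}. In particular the Pleijel constant $\limsup\nu(u_k)/k$ is zero. Moreover, the nodal count has a limiting distribution without any normalization:
\begin{equation}\label{eq:intro2}
\lim_{K\to\infty}\frac1K\,\#\{k\leq K:\ \nu(u_k)=2m\}=\frac{1}{\zeta(d)\,m^d},\qquad m=1,2,\dots;
\end{equation}
see Theorem \ref{thm:law}. Both statements hold on every flat torus, whatever the multiplicities of its Laplacian.

For these operators, then, Hoffmann-Ostenhof's question has a positive answer with a sharp power rate. We do not answer his question for arbitrary operators, and we say nothing about chaotic systems. We also do not know whether the logarithm in \eqref{eq:intro1} is needed.

The closest earlier result on frequencies is due to Wang \cite{Wa}. She proved that on the square $2$-torus, for generic trigonometric polynomials $V$, the Fourier series of each eigenfunction is exponentially localized near finitely many points. Perturbation theory for most frequencies goes back at least to \cite{FKT}. For the upper bound in \eqref{eq:intro1} we need more precise information: all eigenfunctions must be covered, including the resonant ones, and only one pair of opposite directions may occur.

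Several of our tools are borrowed.
\begin{itemize}
\item The clustering of lattice points near a sphere is a variant of a lemma of Granville and Spencer, in the form used by Bourgain \cite{Bo1} and by Berti and Maspero \cite{BeMa}.
\item Separating quasi-eigenvalues through their derivatives in a parameter is an idea of Hassell \cite{Ha} and of Gomes and Hassell \cite{GH}. Our Lemma \ref{lem:density} is a quantitative relative of Uhlenbeck's genericity argument \cite{Uh}.
\item Counting sufficiently high nodal domains through polynomial approximation is the method of \cite{BPPPSS}. Here we use one global polynomial with a thin Newton polytope, and we prove that all nodal domains are sufficiently high.
\end{itemize}

\subsection{Organization}~\\
Part 1 concerns frequencies. Section \ref{sec:shell} contains deterministic preliminaries. The localization theorem is stated in Section \ref{sec:loc} and proved in Section \ref{sec:locproof}.

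Part 2 concerns nodal domains. Its results are stated in Section \ref{sec:main}. The upper bound is proved in Section \ref{sec:upper}, and the lower bound and the limit law in Section \ref{sec:regular}. Appendix \ref{app} recalls an inequality for analytic functions.

\part{The frequencies of an eigenfunction}

\section{The energy shell}\label{sec:shell}

\subsection{Setting}~\\
Unless stated otherwise, constants may depend on $\Lambda,\sigma,\kappa,V_0$. Choose $C_0$ such that $|\widehat V(q)|\leq C_0e^{-\sigma|q|}$ for all values of the random variables. Put $\beta=\min\{\sigma/2,1\}$ and $W=C_0\sum_qe^{-\sigma|q|/2}$, so that
$$
\|V\|_\infty\leq\sum_q|\widehat V(q)|e^{\beta|q|}\leq W .
$$
For a large integer $N$ let
$$
I_N=[N-1,N+2],\qquad \Sigma_N=\big\{\xi\in\Lambda:\ \big||\xi|^2-N\big|\leq2W+2\big\}.
$$
The shell $\Sigma_N$ is not random, and $\#\Sigma_N\leq CN^{d/2}$. We write $B(\xi,r)=\{\eta\in\Lambda:|\eta-\xi|\leq r\}$. For $B\subset\Lambda$, let $P_B$ be the projection onto functions with Fourier support in $B$, and let $H_B=P_BHP_B$, acting on the range of $P_B$.

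\begin{lemma}\label{lem:decay}
Let $B$ be finite or equal to $\Lambda$, and let $w$ be an eigenfunction of $H_B$ with eigenvalue $\mu\in I_N$. Then
$$
|\widehat w(\eta_0)|\leq\max_{\xi\in\Sigma_N\cap B}e^{-\beta|\eta_0-\xi|}\,|\widehat w(\xi)|\qquad\text{for all }\eta_0\in\Lambda .
$$
\end{lemma}

\begin{proof}
The function $\eta\mapsto e^{-\beta|\eta_0-\eta|}|\widehat w(\eta)|$ attains its maximum $M>0$ at some $\eta\in B$. If $\eta\notin\Sigma_N$, then $||\eta|^2-\mu|\geq2W$, and the eigenvalue equation gives
$$
2WM\leq\sum_q|\widehat V(q)|\,e^{-\beta|\eta_0-\eta|}|\widehat w(\eta-q)|\leq WM,
$$
which is impossible. Hence $\eta\in\Sigma_N$. Finally, $|\widehat w(\eta_0)|\leq M$.
\end{proof}

\subsection{Gaps in the shell}~\\
For $b\geq2$ we put $A_b=((d+2)b)^{d+1}$.

\begin{lemma}\label{lem:gap}
There is $r_*$ such that, for all $r\geq r_*$, $b\geq2$ and $\xi\in\Sigma_N$, one can find $D\in[r,r^{A_b}]$ with
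$$
\Sigma_N\cap B(\xi,D^b)\subset B(\xi,D).
$$
\end{lemma}

\begin{proof}
Let $r_j=r^{((d+2)b)^j}$, and let $F_j\subset\R^d$ be the linear span of $(\Sigma_N\cap B(\xi,r_j))-\xi$. These spaces increase, so $F_j=F_{j+1}$ for some $0\leq j\leq d$. We take $D=r_j^{d+2}$, so that $D^b=r_{j+1}$.

We may assume $F_j\neq\{0\}$. Choose a basis $l_1,\dots,l_n$ of $F_j$ with $\xi+l_i\in\Sigma_N\cap B(\xi,r_j)$. Then $|\xi\cdot l_i|\leq r_j^2$. Moreover $|l_1\wedge\dots\wedge l_n|\geq c>0$, because the exterior powers of $\Lambda$ are discrete. So the dual basis has norms at most $Cr_j^{d-1}$, and the orthogonal projection $P$ onto $F_j$ satisfies $|P\xi|\leq Cr_j^{d+1}$.

If $\xi'\in\Sigma_N\cap B(\xi,r_{j+1})$, then $\xi'-\xi\in F_j$. Hence $|P\xi'|^2-|P\xi|^2=|\xi'|^2-|\xi|^2\leq4W+4$, and $|\xi'-\xi|\leq|P\xi'|+|P\xi|\leq D$.
\end{proof}

\subsection{Blocks}~\\
A \emph{block of level $N$} is a ball $B(\xi,\rho)$ with $\xi\in\Sigma_N$ and integer radius $\rho$, such that
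$$
(\log N)^2\leq\rho\leq N^{1/8},\qquad\Sigma_N\cap B(\xi,2\rho)\subset B(\xi,\rho/2).
$$
Blocks are almost decoupled from the rest of the lattice.

\begin{lemma}\label{lem:block}
Let $N$ be large and let $B=B(\xi,\rho)$ be a block of level $N$.
\begin{enumerate}
\item If $w$ is a normalized eigenfunction of $H_B$ with eigenvalue $\mu\in I_N$, then $\|(H-\mu)w\|\leq e^{-\beta\rho/4}$.
\item If $u$ is a normalized eigenfunction of $H$ with eigenvalue $E\in I_N$, then
$$\dist(E,\spec H_B)\,|\widehat u(\xi)|\leq e^{-\beta\rho/4}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Lemma \ref{lem:decay} gives $|\widehat w(\eta)|\leq e^{-\beta(|\eta-\xi|-\rho/2)}$. The Fourier coefficients of $Vw$ obey the same bound multiplied by $W$. Since $(H-\mu)w=(1-P_B)Vw$, it remains to sum over $|\eta-\xi|>\rho$.

(2) We have $(H_B-E)P_Bu=-P_BV(1-P_B)u$. Let $\eta\in B$ and $\eta'\notin B$. Either $|\eta-\eta'|\geq\rho/2$, or $\dist(\eta',\Sigma_N)\geq\rho/2$. In the second case $|\widehat u(\eta')|\leq e^{-\beta\rho/2}$ by Lemma \ref{lem:decay}. So each of the $O(\rho^d)$ Fourier coefficients of the right side is at most $2We^{-\beta\rho/2}$. We conclude by $\|P_Bu\|\geq|\widehat u(\xi)|$.
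\end{proof}

\section{Main result on the frequencies}\label{sec:loc}

We write $d_\xi(\eta)=\min\{|\eta-\xi|,|\eta+\xi|\}$.

\begin{theorem}\label{thm:loc}
There are $b_0\geq2$ and $\delta_0>0$, depending only on $d$, such that almost surely the following holds for all large $N$. Let $u$ be a normalized eigenfunction of $H$ with eigenvalue in $[N,N+1)$, let $\xi\in\Sigma_N$ satisfy $|\widehat u(\xi)|\geq N^{-d}$, and let $(\log N)^2\leq r\leq N^{\delta_0}$. Then
$$
|\widehat u(\xi')|\leq e^{-r}\qquad\text{for all }\xi'\in\Sigma_N\text{ with }d_\xi(\xi')>r^{b_0}.
$$
\end{theorem}

Together with Lemma \ref{lem:decay} and the symmetry $\Sigma_N=-\Sigma_N$, this gives the form that we shall use.

\begin{corollary}\label{cor:loc}
In the situation of Theorem \ref{thm:loc}, assume that $\Sigma_N\cap B(\xi,r^{b_0})\subset B(\xi,D)$ for some $D\geq0$. Then, for all $\eta\in\Lambda$,
$$
|\widehat u(\eta)|\leq\max\big\{e^{-\beta(d_\xi(\eta)-D)},\ e^{-r}e^{-\beta\dist(\eta,\Sigma_N)}\big\}.
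$$
\end{corollary}

\section{Proof of the localization theorem}\label{sec:locproof}

If two blocks have almost equal eigenvalues, we show that the corresponding eigenfunctions have almost equal densities. We then show that the density determines the center of a block, approximately and up to sign. Throughout, $n_w=|w|^2$ and $a=9d+2$.

\subsection{Comparing densities}~\\
We start with a fact about matrices.

\begin{lemma}\label{lem:cross}
Let $A(t)=A_0+tA_1$ and $A'(t)=A_0'+tA_1'$ be Hermitian matrices of sizes $n$ and $n'$. Let $\mu(t)$ and $\mu'(t)$ be their $i$-th and $j$-th eigenvalues, and let $\delta,\tau>0$. Consider the set of $t\in[-1,1]$ for which $|\mu(t)-\mu'(t)|\leq\delta$ and some corresponding unit eigenvectors $w,w'$ satisfy
$$
|\langle A_1w,w\rangle-\langle A_1'w',w'\rangle|\geq\tau .
$$
This set has measure at most $2nn'\delta/\tau$.
\end{lemma}

\begin{proof}
The function $f=\mu-\mu'$ is Lipschitz. By analytic perturbation theory \cite[Chapter II]{Ka}, outside a finite subset of $[-1,1]$ its derivative equals $\langle A_1w,w\rangle-\langle A_1'w',w'\rangle$ for every choice of $w,w'$.

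A solution of $f(t)=s$ is a root of $\det(A(t)\otimes1-1\otimes A'(t)-s)$. This is a polynomial in $t$ of degree at most $nn'$, and it is nonzero for all but finitely many $s$. The area formula gives $\int_{\{|f|\leq\delta\}}|df/dt|\,dt\leq2nn'\delta$, and the claim follows.
\end{proof}

\begin{lemma}\label{lem:density}
Almost surely the following holds for all large $N$. Let $B,B'$ be blocks of level $N$, and let $w,w'$ be normalized eigenfunctions of $H_B,H_{B'}$ whose eigenvalues differ by at most $N^{-a}$. Then
\begin{equation}\label{eq:density}
|\widehat n_w(q)-\widehat n_{w'}(q)|\leq N^{-2d}e^{\sigma|q|}\qquad\text{for all }q\in\Lambda .
\end{equation}
\end{lemma}

\begin{proof}
The left side vanishes for $q=0$ and for $|q|>2N^{1/8}$, and it is even in $q$. For the remaining $q\in\Lambda_+$ we apply Lemma \ref{lem:cross} with $t=g_q$ or $t=h_q$, the other variables being fixed. Here $\langle A_1w,w\rangle$ is $\kappa e^{-\sigma|q|}$ times the integral of $n_w$ against $\cos(q\cdot x)$ or $\sin(q\cdot x)$. If \eqref{eq:density} fails, one of the two differences is at least $\tau=\kappa N^{-2d}/2$.

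For large $N$ there are at most $N^d$ blocks, each has at most $N^d$ points, and there are at most $N^d$ relevant $q$. Summing over pairs of blocks, pairs of eigenvalue indices and $q$, we bound the probability of failure at level $N$ by
$$
C\,N^{2d}\cdot N^{2d}\cdot N^d\cdot N^{2d}N^{-a}N^{2d}=CN^{-2}.
$$
The Borel--Cantelli lemma completes the proof.
\end{proof}

\subsection{The density and the center of a block}~\\
For a finite measure $n$ on $\T$ put
$$
G_n(q)=2i\int_\T(q\cdot\nabla V)\,e^{-iq\cdot x}\,dn=-2\sum_{p\in\Lambda}(q\cdot p)\,\widehat V(p)\,\widehat n(q-p).
$$
The next lemma is the balance of momentum for a stationary state, written in Fourier variables.

\begin{lemma}\label{lem:identity}
For each $q\in\Lambda\setminus\{0\}$ there is $C_q$ such that the following holds for large $N$. Let $B=B(\xi,\rho)$ be a block of level $N$, and let $w$ be a normalized eigenfunction of $H_B$ with eigenvalue $\mu\in I_N$. If $m=2\xi\cdot q$ satisfies $|m|\geq C_q\rho$, then
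$$
|\widehat n_w(q)|\leq\frac{4W}{|m|},\qquad\big|m^2\,\widehat n_w(q)+G_{n_w}(q)\big|\leq C_q\frac{\rho^2}{|m|}.
$$
\end{lemma}

\begin{proof}
Put $c(\eta)=\widehat w(\eta+q)\overline{\widehat w(\eta)}$ and $\phi(\eta)=|\eta+q|^2-|\eta|^2$. Then $\widehat n_w(q)=\sum c(\eta)$, and $|\phi-m|\leq C_q'\rho$ on the support of $c$. We may therefore assume that $|\phi|\geq|m|/2$ there.

The sequence $(|\eta|^2-\mu)\widehat w(\eta)$ consists of the Fourier coefficients of $-P_BVw$, so its $\ell^2$-norm is at most $W$. By the Schwarz inequality $\sum|\phi c|\leq2W$, whence
\begin{equation}\label{eq:csum}
\sum|c|\leq4W/|m| .
\end{equation}
This proves the first bound.

Let $X$ be multiplication by $e^{-iq\cdot x}$ and let $\Phi=\phi(-i\nabla)$. Then
$$
[X,H]=\Phi X,\qquad[\Phi X,H]=\Phi^2X-2i(q\cdot\nabla V)X .
$$
By Lemma \ref{lem:block}(1), the expectations of both commutators in the state $w$ are $O_q(N^{1/2}e^{-\beta\rho/4})=O_q(N^{-2})$. This means that
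$$
\sum\phi\,c=O_q(N^{-2}),\qquad\sum\phi^2c=G_{n_w}(q)+O_q(N^{-2}).
$$
Since $m=O_q(N^{1/2})$, it follows that
$$
m^2\,\widehat n_w(q)+G_{n_w}(q)=\sum(\phi-m)^2c+O_q(N^{-1}).
$$
The second bound now follows from \eqref{eq:csum}.
\end{proof}

To use this identity we need to know that $G$ does not vanish too often. Call a subgroup $L\subset\Lambda$ \emph{primitive} if it is the intersection of $\Lambda$ with a linear subspace. For a coset $\mathfrak c$ of $L$ put
$$V_{\mathfrak c}(x)=\sum_{p\in\mathfrak c}\widehat V(p)e^{ip\cdot x}.$$

\begin{lemma}\label{lem:nozero}
Almost surely, for every primitive $L$ and every $q\in\Lambda\setminus L$, the functions $V_{jq+L}$, $1\leq j\leq d$, have no common zero.
\end{lemma}

\begin{proof}
There are countably many pairs $(L,q)$, so we fix one. The $2d$ cosets $\pm jq+L$ are distinct. Condition on all random variables except the $d$ pairs attached to $\pm q,\dots,\pm dq$. For fixed $x$, the numbers $V_{jq+L}(x)$ are then independent and uniformly distributed in squares of fixed size in $\C$. They are all at most $\varepsilon$ in modulus with probability $O(\varepsilon^{2d})$.

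The functions have a nonrandom Lipschitz bound. Using an $\varepsilon$-net of $\T$, we find that a common zero has probability $O(\varepsilon^d)$ for every $\varepsilon>0$.
\end{proof}

\subsection{Separation of the blocks}~\\
The following proposition is the main step in the proof of Theorem \ref{thm:loc}.

\begin{proposition}\label{prop:sep}
Almost surely there is $K$ such that the following holds for all large $N$. If $B=B(\xi,\rho)$ and $B'=B(\xi',\rho')$ are blocks of level $N$ with $d_\xi(\xi')>K\max\{\rho,\rho'\}^2$, then any two eigenvalues of $H_B$ and $H_{B'}$ in $I_N$ differ by more than $N^{-a}$.
\end{proposition}

\begin{proof}
Fix $V$ satisfying the conclusions of Lemmas \ref{lem:density} and \ref{lem:nozero}, and suppose that the assertion fails. Then there are sequences of levels $N\to\infty$, of blocks $B,B'$ and of normalized eigenfunctions $w,w'$, with eigenvalues in $I_N$, such that \eqref{eq:density} holds and
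$$
d_\xi(\xi')/R^2\to\infty,\qquad R=\max\{\rho,\rho'\}.
$$

\emph{Step 1. Four subgroups.} After passing to a subsequence, we may assume that for every $q\in\Lambda$ each of
$$
\frac{|\xi\cdot q|}{R^2},\qquad\frac{|\xi'\cdot q|}{R^2},\qquad\frac{|(\xi-\xi')\cdot q|}{R^2},\qquad\frac{|(\xi+\xi')\cdot q|}{R^2}
$$
converges in $[0,\infty]$. Let $L_1,\dots,L_4$ be the sets of $q$ for which the respective limit is finite. These are primitive subgroups. They are proper, because $R^2\leq N^{1/4}$ and $d_\xi(\xi')/R^2\to\infty$. Each of them contains $L=L_1\cap L_2$.

We may also assume that $n_w$ converges weakly to a probability measure $n$. By \eqref{eq:density}, so does $n_{w'}$. The first bound of Lemma \ref{lem:identity}, applied to $w$ and to $w'$, shows that $\widehat n$ is supported in $L$.

\emph{Step 2. We have $G_n(q)=0$ for $q\notin L_1\cup\dots\cup L_4$.} Fix $q\notin L_1\cup L_2$ and put $m=2\xi\cdot q$, $m'=2\xi'\cdot q$. The coefficients $\widehat n_w$ and $\widehat n_{w'}$ vanish outside $B(0,2R)$. Hence \eqref{eq:density} and $|\widehat V(p)|\leq C_0e^{-\sigma|p|}$ give
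$$
G_{n_w}(q)-G_{n_{w'}}(q)=O_q(N^{-2d}R^{d+1})=O_q(N^{-1}).
$$
Likewise $m'^2(\widehat n_w(q)-\widehat n_{w'}(q))=O_q(N^{-1})$. Lemma \ref{lem:identity} therefore yields
$$
m^2\,\widehat n_w(q)=-G_{n_w}(q)+O_q(R^2/|m|),\qquad m'^2\,\widehat n_w(q)=-G_{n_w}(q)+O_q(R^2/|m'|).
$$
Both right sides tend to $-G_n(q)$.

Suppose that $G_n(q)\neq0$. Then $|m'|/|m|\to1$ and $|\widehat n_w(q)|\geq c/m^2$ with some $c>0$. Subtracting the two relations, we obtain $|m^2-m'^2|=O(|m|R^2)$, that is, $|m|-|m'|=O(R^2)$. Hence $q\in L_3\cup L_4$, as required.

\emph{Step 3. Conclusion.} Choose $q\in\Lambda$ outside the four proper subgroups $L_i$, and let $\mathfrak c=jq+L$ with $1\leq j\leq d$. This coset meets none of the $L_i$. By Step 2, and since $\widehat n$ is supported in $L$,
$$
0=\sum_{p\in\mathfrak c}G_n(p)\overline{\widehat V(p)}=-2\int\nabla V\cdot\overline{\nabla V_{\mathfrak c}}\,dn=-2\int|\nabla V_{\mathfrak c}|^2\,dn .
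$$
So $\nabla V_{\mathfrak c}=0$ on the support of $n$. Take $v\in\R^d$ orthogonal to $L$ with $v\cdot q\neq0$. Then $v\cdot\nabla V_{\mathfrak c}=ij(v\cdot q)V_{\mathfrak c}$. Thus all $d$ functions $V_{jq+L}$ vanish on the support of $n$, contrary to Lemma \ref{lem:nozero}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:loc}}~\\
Let $A=A_2$, $\delta_0=1/(20A)$ and $b_0=4A+1$. Apply Lemma \ref{lem:gap} with $b=2$ and with $r^2$ in place of $r$, and take $\rho=\lceil2D\rceil$. This shows that every point of $\Sigma_N$ is the center of a block with $r^2\leq\rho\leq3r^{2A}$. For such a block $e^{-\beta\rho/4}\leq e^{-2r}$.

Let $B$ and $B'$ be such blocks around $\xi$ and $\xi'$, and let $E$ be the eigenvalue of $u$. By Lemma \ref{lem:block}(2), $H_B$ has an eigenvalue within $N^de^{-2r}\leq N^{-a}/2$ of $E$. Since $d_\xi(\xi')>r^{b_0}>9Kr^{4A}$, Proposition \ref{prop:sep} gives $\dist(E,\spec H_{B'})\geq N^{-a}/2$. A second application of Lemma \ref{lem:block}(2) gives
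$$|\widehat u(\xi')|\leq2N^ae^{-2r}\leq e^{-r}.$$
This proves the theorem.\qed

\part{Counting the nodal domains}

\section{Main results on the nodal count}\label{sec:main}

We continue to work under Assumption \ref{ass}.

\begin{theorem}\label{thm:main}
There is $C$, depending only on $d$, such that almost surely the following holds.
\begin{enumerate}
\item Every real eigenfunction $u$ of $H$ with sufficiently large eigenvalue $E$ satisfies
$$\nu(u)\leq E^{1/2}(\log E)^C.$$
\item Every orthonormal basis of real eigenfunctions contains infinitely many $u$ with
$$\nu(u)\geq E^{1/2}(\log E)^{-C}.$$
\end{enumerate}
\end{theorem}

By Weyl's law the $k$-th eigenvalue is comparable to $k^{2/d}$, so this implies \eqref{eq:intro1}.

\begin{theorem}\label{thm:law}
Almost surely, \eqref{eq:intro2} holds for every orthonormal basis of real eigenfunctions ordered by eigenvalue.
\end{theorem}

In the rest of the paper we fix a potential for which Theorem \ref{thm:loc} holds. No further randomness is used.

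\section{The upper bound}\label{sec:upper}

\subsection{An approximating polynomial}~\\
Let $u$ be a real normalized eigenfunction with eigenvalue $E\in[N,N+1)$, where $N$ is large, and put $\lambda=\sqrt N$. Choose $\xi\in\Sigma_N$ maximizing $|\widehat u|$ on $\Sigma_N$. Lemma \ref{lem:decay} gives $1\leq CN^{d/2}|\widehat u(\xi)|^2$, so $|\widehat u(\xi)|\geq N^{-d}$.

By Lemma \ref{lem:gap} with $b=3b_0$, there is $D$ such that
\begin{equation}\label{eq:D}
(\log N)^2\leq D\leq(\log N)^{2A_{3b_0}},\qquad\Sigma_N\cap B(\xi,D^{3b_0})\subset B(\xi,D).
\end{equation}
We put $r=D^3$ and $\delta=e^{-\beta r/2}$, and define
$$
f(x)=\sum_{|l|\leq r}\widehat u(\xi+l)\,e^{il\cdot x},\qquad p(x)=2\operatorname{Re}\big(f(x)e^{i\xi\cdot x}\big).
$$
Thus $p$ is the part of the Fourier series of $u$ carried by $B(\xi,r)\cup B(-\xi,r)$. Corollary \ref{cor:loc} gives $|\widehat f(l)|\leq e^{-\beta(|l|-D)}$, and it bounds the coefficients outside the two balls. Summing these bounds, we obtain
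\begin{equation}\label{eq:approx}
\|u-p\|_\infty\leq\delta,\qquad|f(z)|\leq e^{2D}\ \text{ for }|\operatorname{Im}z|\leq\beta/2,\qquad\|f\|_\infty\geq N^{-d}.
\end{equation}
The role of the gap in \eqref{eq:D} is that $\log(1/\delta)$ is much larger than $D$, which controls the growth of $f$.

\subsection{The height of a nodal domain}~\\
We now show that every nodal domain rises above the error in \eqref{eq:approx}.

\begin{proposition}\label{prop:height}
If $N$ is large, then $\sup_\Omega|u|>4\delta$ for every nodal domain $\Omega$ of $u$.
\end{proposition}

\begin{proof}
Assume the contrary, so that $|p|\leq5\delta$ on $\Omega$. Put $J=\lceil D^2\rceil$. We regard functions on $\T$ as periodic functions on $\R^d$.

\emph{Step 1. The polynomial $p$ is small on a ball.} The restriction of a continuous $H^1$ function to one of its nodal domains $\Omega$ belongs to $H^1_0(\Omega)$; see \cite{MP} or \cite[Theorem 2.2]{FH}. So the first Dirichlet eigenvalue of $-\Delta$ on $\Omega$ is at most $E+W$. By the Faber--Krahn inequality for small subsets of a closed manifold \cite{BM}, this eigenvalue is at least $c|\Omega|^{-2/d}$ when $|\Omega|$ is small. Hence $|\Omega|\geq c\lambda^{-d}$.

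Averaging over centers, we find a ball $\mathcal B$ of radius $8J/\lambda$ in which $\Omega$ occupies a fraction at least $\lambda^{-d-1}$. The frequencies of $p$ have length at most $2\lambda$. So on the concentric complex ball of radius $160J/\lambda$ we have $|p|\leq Cr^de^{320J}\leq e^{400J}$. By Lemma \ref{lem:prop},
$$
\sup_{\mathcal B}|p|\leq Ce^{400J}\exp(-cr/\log\lambda)\leq e^{-3J}.
$$
The last inequality holds because $r/(J\log\lambda)\to\infty$.

\emph{Step 2. The amplitude $f$ is small on a ball.} Let $S$ be translation by $\tau=\pi\xi/(2|\xi|^2)$, a quarter of a wavelength, and let $Y=(1-iS)/2$. On $e^{i\eta\cdot x}$ the operator $Y$ acts as multiplication by a number $y(\eta)$ with $|y|\leq1$ and $|1-y|\leq1$. Moreover,
$$|1-y|\leq Cr/\lambda\ \text{ on }B(\xi,r),\qquad|y|\leq Cr/\lambda\ \text{ on }B(-\xi,r).$$
Consider
$$
Q(y)=\sum_{j=J}^{2J-1}\binom{2J-1}{j}y^j(1-y)^{2J-1-j}.
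$$
For such $y$, the binomial theorem gives $|Q(y)|\leq4^J|y|^J$ and $|1-Q(y)|\leq4^J|1-y|^J$. Therefore
$$
\big\|Q(Y)p-fe^{i\xi\cdot x}\big\|_\infty\leq Cr^d(Cr/\lambda)^J.
$$

On the other hand, $Q(Y)$ is a polynomial in $S$ of degree less than $2J$, and the moduli of its coefficients sum to at most $4^J$. Since $2J|\tau|\leq4J/\lambda$, Step 1 implies that on the concentric ball $\frac12\mathcal B$
$$
|f|\leq4^Je^{-3J}+Cr^d(Cr/\lambda)^J\leq e^{-J}.
$$

\emph{Step 3. The amplitude is small everywhere.} Apply Lemma \ref{lem:prop} to $f$ on the concentric ball of fixed radius $\beta/50$, in which $\frac12\mathcal B$ occupies a fraction at least $\lambda^{-d}$. By \eqref{eq:approx}, we obtain $|f|\leq Ce^{2D}\exp(-cJ/\log\lambda)$ on this ball.

Every point of $\T$ is reached by a chain of boundedly many balls of radius $\beta/50$, each overlapping the preceding one in a fixed fraction. Repeated use of Lemma \ref{lem:prop} gives, with new constants,
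$$
\|f\|_\infty\leq C\exp\big(2D-cD^2/\log\lambda\big).
$$
Since $D\geq(\log N)^2$, this contradicts $\|f\|_\infty\geq N^{-d}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}(1)}~\\
We use the theorem of Kouchnirenko and Bernstein \cite{Ko,Be} in the following form. If $d$ Laurent polynomials in $d$ variables have all their exponents in a compact convex set $\mathcal K\subset\R^d$, then they have at most $d!\,\mathrm{vol}(\mathcal K)$ isolated common zeros in $(\C\setminus\{0\})^d$.

Let $\mathcal K$ be the convex hull of the two Euclidean balls of radius $r$ around $\pm\xi$. Its volume is at most $C\lambda r^{d-1}$. For large $N$ it contains $\pm l_1,\dots,\pm l_d$, where $l_1,\dots,l_d$ is a fixed basis of $\Lambda$.

By Sard's theorem, adding to $p$ a suitable small linear combination of the functions $\cos(l_j\cdot x)$ and $\sin(l_j\cdot x)$ produces a Morse function $\tilde p$ with $\|u-\tilde p\|_\infty\leq2\delta$. Its frequencies lie in $\mathcal K$. In the variables $z_j=e^{il_j\cdot x}$, its critical points are nondegenerate, hence isolated, common zeros of the $d$ partial derivatives. So $\tilde p$ has at most $C\lambda r^{d-1}$ critical points.

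Let $\Omega$ be a nodal domain of $u$. Then $|\tilde p|\leq2\delta$ on $\partial\Omega$, while $\sup_\Omega|\tilde p|>2\delta$ by Proposition \ref{prop:height}. Hence $\Omega$ contains a critical point of $\tilde p$, and
$$
\nu(u)\leq C\lambda r^{d-1}=C\lambda D^{3(d-1)}.
$$
In view of \eqref{eq:D}, this is the assertion.\qed

\section{The lower bound and the limit law}\label{sec:regular}

\subsection{Regular frequencies}~\\
For $\xi\in\Lambda\setminus\{0\}$ let $\gcd(\xi)$ be the largest integer $m$ with $\xi\in m\Lambda$. For large $|\xi|$ put $Z=Z(\xi)=(\log|\xi|)^{2b_0+1}$. We call $\xi$ \emph{regular} if
$$
|\xi\cdot l|\geq Z^{d+2}\qquad\text{for all }l\in\Lambda\text{ with }0<|l|\leq Z .
$$
Fix an orthonormal basis $(u_k)$ of real eigenfunctions, with eigenvalues $E_k$. We say that $k$ is \emph{attached} to $\pm\xi$ if
$$\big|E_k-|\xi|^2\big|\leq2W\qquad\text{and}\qquad|\widehat u_k(\xi)|\geq\lfloor E_k\rfloor^{-d}.$$

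\begin{proposition}\label{prop:regular}
If $\xi$ is regular and $|\xi|$ is large, then exactly two indices $k$ are attached to $\pm\xi$. Both satisfy $\nu(u_k)=2\gcd(\xi)$, and neither is attached to another regular pair.
\end{proposition}

\begin{proof}
Let $k$ be attached to $\pm\xi$, and let $N=\lfloor E_k\rfloor$, so that $\xi\in\Sigma_N$. For $0<|l|\leq Z$ we have $||\xi+l|^2-E_k|\geq Z^{d+2}$. Hence $\xi+l\notin\Sigma_N$, and the eigenvalue equation gives $|\widehat u_k(\xi+l)|\leq WZ^{-d-2}$.

We bound the coefficients with $d_\xi(\eta)>Z$ by Corollary \ref{cor:loc}, with $r=(\log N)^2$ and $D=0$. This is allowed because $r^{b_0}\leq Z$. Summing, we find that as $|\xi|\to\infty$,
\begin{equation}\label{eq:plane}
u_k=\sqrt2\cos(\xi\cdot x+\varphi)+v,\qquad\|v\|_\infty+|\xi|^{-1}\|\nabla v\|_\infty=o(1).
\end{equation}
In particular $|\widehat u_k(\xi)|^2=\frac12+o(1)$, so $k$ is attached to no other regular pair.

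By \eqref{eq:plane}, $u_k$ has the sign of the cosine where the latter is at least $\frac12$ in modulus. Elsewhere, $u_k$ is strictly monotone in the direction $\xi$. Its nodal set is therefore a small normal graph over that of the cosine, which consists of $2\gcd(\xi)$ parallel subtori. It follows that $\nu(u_k)=2\gcd(\xi)$.

It remains to count the attached indices. We have
$$\sum_k|\widehat u_k(\xi)|^2=1,\qquad\sum_k(E_k-|\xi|^2)^2|\widehat u_k(\xi)|^2=\|V\|_2^2\leq W^2.$$
So the indices with $|E_k-|\xi|^2|\leq2W$ contribute at least $\frac34$ to the first sum. There are $O(|\xi|^d)$ of them, and the unattached ones among them contribute $o(1)$. Each attached index contributes $\frac12+o(1)$, so there are exactly two.
\end{proof}

\subsection{Proof of Theorem \ref{thm:law}}~\\
For $l\in\Lambda\setminus\{0\}$ and $S,T\geq1$,
\begin{equation}\label{eq:slab}
\#\{\eta\in B(0,S):\ |\eta\cdot l|<T\}\leq CTS^{d-1}.
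\end{equation}
Hence $B(0,S)$ contains at most $S^{d-1}(\log S)^C$ points that are not regular.

The $E_k$ differ from the eigenvalues of $-\Delta$ by at most $W$. So the number of $k$ with $E_k\leq S^2$ is asymptotic to $\#B(0,S)$. By Proposition \ref{prop:regular}, all but $o(S^d)$ of these indices correspond, two for each pair $\pm\xi$, to the regular points of $B(0,S)$, and for them $\nu(u_k)=2\gcd(\xi)$. The lattice points with $\gcd(\xi)=m$ have density $m^{-d}/\zeta(d)$. This gives \eqref{eq:intro2}.\qed

\subsection{Proof of Theorem \ref{thm:main}(2)}~\\
Let $m$ be a large integer, $Z_0=(2\log m)^{2b_0+1}$ and $S=Z_0^{d+1}$. By \eqref{eq:slab}, at most $CZ_0^dS^{d-1}=o(S^d)$ points $\eta\in B(0,S)$ satisfy $|\eta\cdot l|<1$ for some $l\in\Lambda$ with $0<|l|\leq Z_0$. Choose any other $\eta\in B(0,S)$ and put $\xi=m\eta$.

Then $cm\leq|\xi|\leq mS\leq m^2$, so $Z(\xi)\leq Z_0$. Moreover $|\xi\cdot l|\geq m\geq Z_0^{d+2}$ for $0<|l|\leq Z_0$. Thus $\xi$ is regular. An index attached to it satisfies
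$$
\nu(u_k)\geq2m\geq|\xi|/S\geq E_k^{1/2}(\log E_k)^{-C}.
$$
Since $m$ is arbitrarily large, the proof is complete.\qed

\appendix
\part{Appendix}

\section{Propagation of smallness}\label{app}

The following inequality is classical; see, for instance, \cite{Ve}. We include the proof because we need the dependence of the exponent on $\theta$.

\begin{lemma}\label{lem:prop}
There are $c,C>0$, depending only on $d$, with the following property. Let $\mathcal B\subset\R^d$ be a ball of radius $R$, and let $g$ be holomorphic with $|g|\leq M$ on the concentric ball of radius $20R$ in $\C^d$. Let $0<\theta\leq\frac12$ and $0<\varepsilon\leq1$. If $|g|\leq\varepsilon M$ on a set $\mathcal E\subset\mathcal B$ with $|\mathcal E|\geq\theta|\mathcal B|$, then
$$
\sup_{\mathcal B}|g|\leq C\,\varepsilon^{c/\log(1/\theta)}M .
$$
\end{lemma}

\begin{proof}
Fix $x\in\mathcal B$. Polar coordinates around $x$ give a unit vector $v$ such that
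$$\mathcal E'=\{z\in[0,1]:x+2Rzv\in\mathcal E\}$$
has measure at least $c\theta$. The function $h(z)=g(x+2Rzv)$ is holomorphic and bounded by $M$ for $|z|<9$.

Given $n\geq0$, split $\mathcal E'$ into $2(n+1)$ consecutive parts of equal measure, and choose a point in every second part. This gives $z_0,\dots,z_n\in\mathcal E'$ with $|z_i-z_j|\geq c\theta|i-j|/(2n+2)$. The Lagrange interpolation polynomial of $h$ at these points has modulus at $0$ at most
$$
\varepsilon M\Big(\frac{2n+2}{c\theta}\Big)^n\sum_{i=0}^n\frac1{i!\,(n-i)!}\leq(C/\theta)^n\varepsilon M .
$$
By Hermite's remainder formula on the circle $|z|=8$, it differs from $h(0)$ by at most $7^{-n}M$. We conclude by taking $n=\lfloor\log(1/\varepsilon)/\log(7C/\theta)\rfloor$.
\end{proof}

\end{document}
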